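# Pseudo-Anosov braids with prescribed permutation and small dilatation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The least entropy of a pseudo-Anosov braid on $n$ strands has order $1/n$, while pseudo-Anosov pure braids have entropy bounded away from zero. This paper concerns the other cosets of the pure braid group. We show that for a typical permutation the least entropy has order $n^{-1/3}$. For permutations with one long cycle and a fixed list of short cycles, we find the order in every case: it is $1/n$, $(\log n)/n$ or $n^{-1/3}$. The examples come from chains of rotating disks indexed by Farey fractions.

## 1 Introduction

In this paper, we study how the permutation of a pseudo-Anosov braid limits its dilatation. For a permutation $\pi$ of $n$ letters, let $\delta(\pi)$ be the least value of the entropy $\log\lambda(\beta)$ over pseudo-Anosov $n$–braids $\beta$ with permutation $\pi$. It depends only on the cycle type of $\pi$. We write $a_n\asymp b_n$ if $a_n/b_n$ stays between positive constants for large $n$.

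Two extreme cases are understood. Song [So] proved that $\delta(\mathrm{id})\ge\log(2+\sqrt5)$. When $\pi$ is an $n$–cycle, examples of Hironaka and Kin [HK] give $\delta(\pi)\asymp 1/n$. Tsang and Zeng [TZ] determined the minimum over all $\pi$ for large $n$, and Hirose and Kin [HiK] obtained the order $1/n$ in other families of braids.

The permutation is the action of the braid on the homology of the punctured disk. Finding $\delta(\pi)$ is therefore the genus zero case of the problem of how the homological action constrains the dilatation. In genus $g$, Agol, Leininger and Margalit [ALM] showed that the least entropy among maps fixing a $k$–dimensional subspace of homology has order $(k+1)/g$.

Their method gives $\delta(\pi)\ge cr/n$ when $\pi$ has $r$ cycles. A theorem of Tsai [Ts] gives a bound of order $(\log n)/n$ when a bounded power of $\pi$ fixes two letters. For a typical permutation both bounds have order $(\log n)/n$. We know of no better lower bound, and of no upper bound tending to zero. The true order is a different power of $n$.

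**Theorem 1.1** *For each $\epsilon>0$ there is a constant $C$ such that, for all large $n$, at least $(1-\epsilon)\,n!$ permutations $\pi$ of $n$ letters satisfy*
$$C^{-1}n^{-1/3}\le\delta(\pi)\le C\,n^{-1/3}.$$

When all cycles but one have fixed length, we obtain a complete answer. Let $\ell^w$ denote $w$ cycles of length $\ell$.

**Theorem 1.2** *Fix a cycle type $\mu$. Let $\pi_n$ be a permutation of $n$ letters with the cycles of $\mu$ and one further cycle. Then*

1. *$\delta(\pi_n)\asymp 1/n$ if $\mu$ is empty or $\mu=(1)$;*
2. *$\delta(\pi_n)\asymp(\log n)/n$ if $\mu$ is $(1^{w+1})$, $(\ell^w)$ or $(1,\ell^w)$, where $\ell\ge2$ and $w\ge1$; and*
3. *$\delta(\pi_n)\asymp n^{-1/3}$ for all other $\mu$.*

For example, the types $(1,n-1)$, $(2,n-2)$ and $(2,3,n-5)$ give three different orders. The lower bounds of order $n^{-1/3}$ come from the next statement. A *sub-braid* consists of the strands belonging to a union of cycles.

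**Theorem 1.3** *There is a universal constant $c>0$ with the following property. If a pseudo-Anosov $n$–braid $\beta$ has a non-periodic sub-braid whose permutation has order $k$, then*
$$\log\lambda(\beta)\ge \frac{c}{k\,n^{1/3}}.$$

These results do not give a formula valid for every permutation (see Question 5.2).

Section 2 collects the tools, including a criterion for the pseudo-Anosov property with uniformly bounded twisting. In Section 3 we construct the examples. We shear a cylinder, place slowly rotating disks at the heights where the rotation number belongs to a chain of Farey neighbors, and join consecutive heights by half twists. Section 4 gives the lower bounds and proves the three theorems. Section 5 treats hyperelliptic mapping classes and poses two questions.

## 2 Preliminaries

### 2.1 Braids and mapping classes

We work on a sphere $S^2$ with a finite set $X$ of marked points. An $n$–braid, taken modulo the center, is a mapping class with $n+1$ marked points, one of which is a fixed point $\infty$. For a pseudo-Anosov homeomorphism $f$, put $h(f)=\log\lambda(f)$.

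A simple closed curve is *essential* if it has at least two marked points on each side. Two curves *cross* if their geometric intersection number is positive. The Dehn twist about $\gamma$ is $\tau_\gamma$. We use three standard facts (see [FLP], and [HK, Lemma 2.6] for the first).

- **(P1)** A pseudo-Anosov homeomorphism remains pseudo-Anosov, with the same dilatation, if $X$ is replaced by any finite invariant set containing its $1$–pronged points.
- **(P2)** If $Y\subset X$ is invariant, each pseudo-Anosov component of the class of $f$ on $(S^2,Y)$ has entropy at most $h(f)$.
- **(P3)** A curve fixed by a product of nonzero powers of twists about disjoint, non-isotopic essential curves crosses none of them.

### 2.2 Periodic orbits

The first lemma counts orbits by hyperbolic volume, following the approach of [ALM].

**Lemma 2.1** *Let $f$ be pseudo-Anosov on $(S^2,X)$, with $N=|X|$ and $h=h(f)$.*

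1. *The set $X$ consists of fewer than $10Nh$ orbits.*
2. *The map $f$ has at most $20Nh$ periodic orbits of period at most $1/(20h)$.*

**Proof** The mapping torus on $S^2\setminus X$ has one cusp for each orbit in $X$. By Adams [Ad], its volume exceeds the number of cusps. By Kojima and McShane [KM], its volume is at most $3\pi(N-2)h$. This gives (1).

For (2), suppose there are $B$ such orbits, and add them to $X$. Then (1) gives $B\le10h\,(N+B/(20h))$. ∎

We say that $f$ *has a twist of order* $M\ge1$ if it has four fixed points, marked or not, relative to which it is isotopic to $\tau_\gamma^{\pm M}$. Here $\gamma$ separates two of the four points from the other two.

**Lemma 2.2** *Let $f$ be a pseudo-Anosov homeomorphism with a twist of order $M$. Each reduced fraction $p/q\in(0,M)$ determines a periodic orbit of least period $q$, and distinct fractions determine distinct orbits.*

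**Proof** We use the following theorem of Franks [Fr]. Consider a homeomorphism of the closed annulus that is isotopic to the identity and has no wandering points. If a lift has points of rotation numbers $\rho_1<\rho_2$, then each reduced $p/q\in(\rho_1,\rho_2)$ is the rotation number of an orbit of period $q$.

Let $\gamma$ separate $\{u,z\}$ from $\{v,z'\}$. Blow up $u$ and $v$ to their circles of directions in the flat structure of $f$. The resulting annulus homeomorphism preserves a finite measure of full support, so it has no wandering points. The rotation numbers of $z$ and $z'$ are integers that differ by $M$, and for a suitable lift they are $0$ and $M$. Franks's theorem now applies. ∎

### 2.3 Measures of arcs

An *arc* joins marked points and has its interior in $S^2\setminus X$. Let $g$ be pseudo-Anosov with dilatation $\lambda$, and fix a complete hyperbolic metric of finite area on $S^2\setminus X$. One of the invariant measured geodesic laminations of $g$ satisfies
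$$|g(a)|=\lambda|a|,$$
where $|a|$ is the transverse measure of the geodesic homotopic to the arc $a$.

Geodesics minimize this measure in their homotopy classes. Each complementary region contains at most one puncture, so $|a|>0$ if $a$ has distinct endpoints. The lamination misses a neighborhood of the punctures, so the sides of an ideal triangle satisfy the triangle inequality.

**Lemma 2.3** *Let $H_j$ be the half twists about finitely many disjoint arcs $c_j$. Put $H=\prod H_j^{k_j}$, where $|k_j|\le K$, and let $R=\max|c_j|$. If an arc $a$ meets $\bigcup c_j$ in $\nu$ points, each a transverse crossing or a common endpoint, then*
$$|H(a)|\le|a|+4K\nu R.$$
*If $\nu=0$, then $H(a)=a$.*

**Proof** Make all the arcs geodesic, which does not increase $\nu$, and support $H_j$ in a thin neighborhood of $c_j$. At each point of $a\cap c_j$, the map $H$ inserts at most two spirals of $|k_j|$ half turns around $c_j$. As the neighborhood shrinks, each spiral has limiting measure at most $(|k_j|+1)|c_j|\le2KR$. ∎

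### 2.4 A criterion for the pseudo-Anosov property

Long and Morton [LM] and Fathi [Fa] produced pseudo-Anosov maps by twisting about a curve whose orbit fills. We need a version for many curves, with exponents bounded independently of the number of curves.

Let $\psi$ be a mapping class of $(S^2,X)$, and let $\gamma_1,\dots,\gamma_s$ be disjoint, non-isotopic essential curves, where $s\ge1$. Call a curve *free* if it crosses no $\gamma_i$.

**Lemma 2.4** *Suppose that*

- **(C1)** *if $t\ge1$ and $\psi(\gamma_j),\dots,\psi^t(\gamma_j)$ are all free, then $\psi^t(\gamma_j)$ is not one of the $\gamma_i$; and*
- **(C2)** *no essential periodic curve of $\psi$ has all its iterates free.*

*Then there are sets $E_j$ of at most $13$ integers such that $\bigl(\prod\tau_{\gamma_j}^{b_j}\bigr)\psi$ is pseudo-Anosov whenever $b_j\notin E_j$ for all $j$.*

**Proof** Put $S=S^2\setminus X$. Let $W$ be the mapping torus of $\psi$ on $S$, with the curves $\gamma_j$ removed from one fiber. Let $\Sigma$ be what remains of that fiber. The manifold $W$ is irreducible, $\Sigma$ is incompressible, and $W\setminus\Sigma=S\times(0,1)$. We show that $W$ is hyperbolic.

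Let $V\subset W$ be an incompressible torus meeting $\Sigma$ minimally. Since $\pi_1S$ is free, $V$ meets $\Sigma$ and is cut by it into incompressible annuli. By Waldhausen [Wa], each annulus is vertical or is parallel to an annulus in $S\times\{0,1\}$. In the second case, minimality forces that annulus to contain some $\gamma_j$, so the piece of $V$ passes under or over $\gamma_j$.

If all the pieces are vertical, the curves of $V\cap\Sigma$ form a periodic orbit of free curves. They are peripheral by (C2), so $V$ is homotopic into a cusp.

Otherwise some piece passes under a curve $\gamma_j$. Follow $V$ upward from either end of this piece. We traverse $t\ge0$ vertical annuli and then pass over some $\gamma_i$. Thus $\psi^t(\gamma_j)=\gamma_i$, and the intermediate curves are free. By (C1), $t=0$. Hence the pieces of $V$ pass alternately under and over the same curve $\gamma_j$, and $V$ is again homotopic into a cusp. In both cases $V$ is boundary parallel [Wa].

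The splitting of $\pi_1W$ along $\Sigma$ has a minimal Bass–Serre tree with vertices of infinite valence. An infinite cyclic normal subgroup would act trivially on this tree. It would then be normal in the non-abelian free group $\pi_1S$, which is impossible. So $W$ is not Seifert fibered, and it is hyperbolic by Thurston's theorem [Th].

By Shimizu's lemma, the cusp neighborhoods on whose boundaries the shortest slope has length $1$ have disjoint interiors. Composing with $\tau_{\gamma_j}^{b}$ corresponds to filling along a slope $\mathsf m_j\pm b\,\mathsf l_j$, where $\mathsf l_j$ has length at least $1$. The set $E_j$ of $b$ for which this slope has length at most $6$ therefore has at most $13$ elements.

By the theorem of Agol [Ag] and Lackenby [La], together with hyperbolization, filling along slopes longer than $6$ gives a hyperbolic manifold. Its monodromy is then pseudo-Anosov. ∎

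## 3 Main examples

We define the examples in Section 3.1, show that they are pseudo-Anosov in Section 3.2, and bound their dilatations in Section 3.3. The parameters are chosen in Section 3.4.

As in the braids of [HK], long cycles of permuted arcs keep the dilatation small. For the role of Farey intervals in the dynamics of pseudo-Anosov maps of the annulus, see Boyland [Bo].

### 3.1 Farey chains

A *Farey chain* is a sequence of reduced fractions $\theta_j=p_j/q_j$, for $0\le j\le s$ with $s\ge1$, such that

- **(F1)** $|p_{j+1}q_j-p_jq_{j+1}|=1$ and $q_j\ne q_{j+1}$ for $0\le j<s$; and
- **(F2)** $q_j>q_{j-1}$ and $q_j>q_{j+1}$ whenever $0<j<s$ and $\theta_j$ is a local extremum.

*Weights* for the chain are integers $Q_j=m_jq_j$, where $m_j$ is an integer that is even for $0<j<s$, such that
$$Q_j\ge5(q_{j-1}+q_j+q_{j+1}).\tag{1}$$
Here $q_{-1}=q_{s+1}=0$. Rounding the right side up to a multiple of $2q_j$ gives weights with
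$$\sum Q_j\le17\sum q_j.\tag{2}$$

View $S^2$ as the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$ together with two *poles*. Fix a positive $\eta<1/(10\max q_j)$. The *islands of level $j$* are the disks of radius $\eta$ with *centers* $(i/q_j,\,j)$, for $0\le i<q_j$. The concentric circles of radius $\eta/2$ are the *rings*.

Place $m_j$ equally spaced points on the ring about $(0,j)$. Include its top point if $j<s$, and its bottom point if $j>0$. These points and their translates on the other rings of level $j$ are the $Q_j$ *ring points* of that level.

Let $\theta(y)$ equal $\theta_j$ on $[j-\eta,j+\eta]$, be linear between these intervals, and be constant beyond the first and last. Let $\rho_j$ rotate the disk bounded by the ring about $(0,j)$ through the angle $2\pi/m_j$, with the angle decreasing linearly to $0$ at the boundary of that island. The rotation is clockwise if the chain increases at $j$, and counterclockwise if it decreases. At an interior local extremum, choose either direction. Define
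$$F(x,y)=\rho_0\cdots\rho_s\,(x+\theta(y),\,y).$$
The centers of level $j$ form one orbit of $F$, and the ring points of level $j$ form another.

For $0\le j<s$, let $c_j$ be the vertical segment from the top of the ring about $(0,j)$ to the bottom of the ring about $(0,j+1)$. These arcs are disjoint. Let $H_j$ be the half twist about $c_j$, and put
$$H=\prod H_j^{k_j},\qquad g=H\circ F.$$

**Theorem 3.1** *Let $X$ consist of all ring points and any $F$–invariant set of centers and poles. There are odd integers $k_j$, of any prescribed signs and with $|k_j|\le27$, for which $g$ is pseudo-Anosov on $(S^2,X)$.*

*The map $g$ permutes the ring points in one cycle of length $\sum Q_j$ and agrees with $F$ on the rest of $X$. It satisfies*
$$h(g)\le\max\ \frac1{q'}\log\frac{10^4\,q'}{q},\tag{3}$$
*where $q<q'$ ranges over the pairs of consecutive denominators of the chain.*

### 3.2 Orbits of the connecting arcs

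Fix $j$, and write $\{\theta_j,\theta_{j+1}\}=\{p/q,\ p'/q'\}$ with $q<q'$. Let $A$ be the annulus $j\le y\le j+1$, with the open disks bounded by the rings removed. All its marked points lie on its boundary.

Lift $F$ to the plane by the same formula, and lift $c_j$ to the line $x=0$. Let $P_t$ and $P'_t$ be the images of its endpoints under the $t$th iterate. Here $P_t$ belongs to the level of $p/q$, and $P'_t$ to the level of $p'/q'$.

**Lemma 3.2** *For $1\le t\le q+q'$, the arc $F^t(c_j)$ lies in $A$, misses $c_i$ for $i\ne j$, and shares no endpoint with any $c_i$. Up to isotopy it is disjoint from $c_j$, unless $t=q'$ or $t=q+q'$. At these two times it crosses $c_j$ at most twice, and at $t=q+q'$ there is a crossing that cannot be removed.*

**Proof** The point $P_t$ lies on the ring whose center has first coordinate $tp/q$. It has been rotated through the angle $2\pi\lfloor t/q\rfloor/m$, where $m$ is the number of points on that ring. By (1), this angle is at most $2\pi/5$. The corresponding statements hold for $P'_t$. The other points of the arc are rotated by smaller angles or are moved horizontally. Hence $F^t(c_j)$ lies in $A\cap\{j<y<j+1\}$.

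If $q\nmid t$, then $tp/q$ is at distance at least $1/q$ from $\mathbb Z$. If $q\mid t$, the angle of rotation is nonzero. In both cases the first coordinate of $P_t$ is not an integer, and the same is true of $P'_t$. This proves the first assertion. After an isotopy in $A$, the number of crossings with $c_j$ equals the number of integers between the first coordinates of $P_t$ and $P'_t$.

Let $t<q+q'$ and $t\ne q'$. By (F1), no integer lies strictly between $tp/q$ and $tp'/q'$, and $tp'/q'$ is not an integer. Suppose that $tp/q$ is an integer. By (F2), $p/q$ is not an interior local extremum. Our choice of direction then moves $P_t$ horizontally toward $P'_t$, since a clockwise rotation moves the top of a ring to the right and the bottom to the left. So there is no crossing.

At the two remaining times, $|tp/q-tp'/q'|\le3/2$, which allows at most two crossings. At $t=q+q'$, the integer $p+p'$ lies between these two numbers, at distances $1/q$ and $1/q'$. The corresponding lifts of the two arcs have linked endpoints. Since $A\setminus X$ is incompressible, this crossing cannot be removed. ∎

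**Proposition 3.3** *There are odd $k_j$, of prescribed signs and with $|k_j|\le27$, such that $g$ is pseudo-Anosov.*

**Proof** Let $\gamma_j$ bound a regular neighborhood of $c_j$, so that $H_j^2=\tau_{\gamma_j}$. Let $e_j=\pm1$ be the prescribed signs. We apply Lemma 2.4 to $\psi=\bigl(\prod H_j^{e_j}\bigr)F$. The half twists preserve the $\gamma_j$ and fix every free curve, so (C1) and (C2) may be checked for $F$.

By Lemma 3.2, the curve $F^t(\gamma_j)$ is not one of the $\gamma_i$ for $1\le t\le q+q'$, and it crosses $\gamma_j$ at $t=q+q'$. This gives (C1).

For (C2), let $d$ be a common multiple of the $Q_j$. Then $F^d$ is a product of twists about the island boundaries, with exponents $\pm d/Q_j$, and about the circles $y=j+\frac12$, with exponents $\pm d/(q_jq_{j+1})$.

An island boundary is isotopic to another of these curves only when it bounds the sole island at an end level. The exponents do not cancel in that case, by (1). By (P3), an essential periodic curve $\alpha$ can therefore be made disjoint from all the island boundaries.

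Suppose that all iterates of $\alpha$ are free. Then the two endpoints of each arc $F^t(c_j)$ lie on the same side of $\alpha$.

If $\alpha$ lies in an island, its inner side contains a ring point. That point is joined to another level by one of these arcs, which is a contradiction.

So $\alpha$ lies outside all the islands. Since $q_j$ and $q_{j+1}$ are coprime, the arcs $F^t(c_j)$ join every island of level $j$ to every island of level $j+1$. Thus all islands lie on one side of $\alpha$, and the other side must contain both poles as marked points. Then $\alpha$ crosses the circle $y=\frac12$, contrary to (P3). This proves (C2).

Finally, choose $b_j\in\{0,e_j,\dots,13e_j\}$ outside $E_j$, and put $k_j=2b_j+e_j$. ∎

### 3.3 Inequalities for the dilatation

**Proposition 3.4** *Suppose that $g$ is pseudo-Anosov with dilatation $\lambda$, and that $|k_j|\le K$. Then some pair $q<q'$ of consecutive denominators satisfies*
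$$\lambda^{q'}(1-\lambda^{-q})\le2+136K.\tag{4}$$

**Proof** Choose $j$ for which $R=|c_j|>0$ is largest, and use the notation of Section 3.2. We may assume that $\lambda^{q'}\ge2$.

Call an arc of a ring between consecutive ring points an *edge*. At level $i\in\{j,j+1\}$, the map $F$ permutes the $Q_i$ edges cyclically. At most four of them meet a connecting arc, each at one endpoint. Applying Lemma 2.3 once around the cycle gives
$$\lambda^{Q_i}|e|\le|e|+16KR\,\lambda^{Q_i}$$
for each edge $e$ of that level. Since $Q_i\ge q'$, we obtain
$$|e|\le32KR.\tag{5}$$

Put $a_t=|F^t(c_j)|$. Then $\lambda a_{t-1}=|H(F^t(c_j))|$, so Lemmas 2.3 and 3.2 give
$$a_q=\lambda^qR,\qquad a_{q'}\ge(\lambda^{q'}-8K)R,\qquad a_{q+q'}\ge\lambda^qa_{q'}-8KR.\tag{6}$$

Let $D$ be the translation $(x,y)\mapsto(x+1,y)$. In the universal cover of $A$, consider the sequence of marked points
$$P_{q+q'},\quad D^pP_{q'},\quad D^pP'_{q'},\quad D^{p+p'}P'_0,\quad D^{p+p'}P_0,\quad D^{p'}P_q,\quad D^{p'}P'_q,\quad P'_{q+q'}.$$
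The first, third, fifth and seventh steps are lifts of edges. The other three are lifts of $F^{q'}(c_j)$, $c_j$ and $F^q(c_j)$. The cover is simply connected and has no marked points in its interior, so the triangle inequality applies. With (5), it gives
$$a_{q+q'}\le a_{q'}+R+a_q+128KR.$$
Combining this with (6), we find
$$(\lambda^q-1)(\lambda^{q'}-8K)\le1+\lambda^q+136K.$$
Hence $(\lambda^q-1)\lambda^{q'}\le(2+136K)\lambda^q$. ∎

**Proof of Theorem 3.1** Choose the $k_j$ by Proposition 3.3. Since $k_j$ is odd, $H_j^{k_j}$ transposes a ring point of level $j$ with one of level $j+1$. These transpositions merge the $s+1$ cycles of ring points into one.

Put $h=h(g)$, and take $q,q'$ as in (4) with $K=27$. If $hq'\le1$, then (3) holds. Otherwise
$$1-\lambda^{-q}\ge1-e^{-q/q'}\ge \frac{q}{2q'},$$
and (4) gives $e^{hq'}\le7348\,q'/q$. ∎

### 3.4 Choosing the chain

We first use a chain that oscillates about one fraction.

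**Proposition 3.5** *Fix $\ell,w\ge1$ and $e\in\{0,1,2\}$. For all large $L$, there is a pseudo-Anosov map of a marked sphere with entropy $O((\log L)/L)$ whose marked points form one $L$–cycle, $w$ cycles of length $\ell$, and $e$ further fixed points.*

**Proof** For $k\ge2$, put $q=2k\ell+1$, $\theta^-=2k/q$ and $\theta^+=2k/(q-2)$. The sequence
$$\theta^-,\ \tfrac1\ell,\ \theta^+,\ \tfrac1\ell,\ \theta^-,\ \dots$$
with $2w+1$ terms is a Farey chain.

Start with weights satisfying (2). Since $q\equiv1\pmod{2\ell}$, we can make the total weight congruent to $L$ modulo $2\ell$ by adding fewer than $2\ell$ copies of $q$ to $Q_0$. If $L\ge(34w+17+2\ell)q$, we can then reach $L$ by adding a multiple of $2\ell$ to $Q_1$.

Take the largest such $k$, so that $q\asymp L$. Mark $e$ poles and the centers at the $w$ levels with $\theta_j=1/\ell$, and apply Theorem 3.1. ∎

The exponent $1/3$ comes from a chain that crosses a whole interval of rotation numbers.

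**Proposition 3.6** *Let $M\ge1$ and $L\ge1768(M+2)$. There is a pseudo-Anosov homeomorphism $f$ of a marked sphere which permutes the marked points in one $L$–cycle, has a twist of order $M$, and satisfies*
$$h(f)\le61\left(\frac{M+2}{L}\right)^{1/3}.$$

**Proof** Put $M'=M+2$, and define $T\ge2$ by $L=221M'T^3$. Start with the sequence $0,1,\dots,M'$. Whenever two consecutive terms have denominators $q\le q'$ with $q\,q'^3<T^4$, insert their mediant. The process ends with an increasing Farey chain.

An ordered pair of denominators occurs at most once in the subdivision of a unit interval. The inserted denominators in each unit interval therefore sum to at most
$$2\sum_{q<T}\ \sum_{q\le q'<(T^4/q)^{1/3}}(q+q')\ \le\ 4\sum_{q<T}(T^4/q)^{2/3}\ \le\ 12T^3.$$
Thus $\sum q_j\le13M'T^3$, and (2) gives weights of total at most $L$. Since $q_0=1$, we can increase $Q_0$ until the total equals $L$.

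Mark the centers at the four levels with $\theta_j=0,\ 1,\ M+1,\ M+2$, and apply Theorem 3.1, with signs to be chosen below. We have $\log(10^4x)\le10x^{1/4}$ for $x\ge1$, so (3) gives
$$h(g)\le\max\ \frac{10}{(q\,q'^3)^{1/4}}\le\frac{10}{T}.$$
This is the required bound.

Relative to the four centers alone, the maps $H_j$ and $\rho_j$ are isotopic to the identity. The shear is the $M$th power, up to sign, of the twist separating the lower two centers from the upper two. So the pseudo-Anosov representative $f$ of $g$ has a twist of order $M$. By (P1), it remains to choose the signs so that none of these four centers is $1$–pronged.

Let $z$ be one of them, and let $m\ge5$ be the number of points on its ring. In the upper half-plane covering $S^2\setminus X$, put a lift of $z$ at infinity. The lifts of the radii from $z$ to its ring points end at real numbers $\xi_t$. We normalize these so that
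$$\xi_t<\xi_{t+1},\qquad \xi_{t+m}=\xi_t+1,$$
and so that a lift of $F$ sends $\xi_t$ to $\xi_{t+1}$.

The lift of $H$ that is the identity near infinity fixes $\xi_t$, unless the corresponding radius ends on some $c_j$. In that case it fixes $\xi_{t-1}$ and $\xi_{t+1}$, and we choose the sign of $k_j$ so that it does not decrease $\xi_t$. These choices do not conflict, because each $c_j$ meets at most one level with denominator $1$.

The resulting lift $\tilde g$ satisfies $\xi_{t+1}\le\tilde g(\xi_t)\le\xi_{t+2}$ for all $t$. Its translation number lies in $[1/m,2/m]$, and so is not an integer. If $z$ were $1$–pronged, the lifts of the spike of the complementary monogon at $z$ would give a $\tilde g$–invariant coset of $\mathbb Z$ in $\mathbb R$. The translation number would then be an integer. Hence $z$ has at least two prongs. ∎

**Corollary 3.7** *Suppose that a permutation has at most $w$ cycles of each length, and has a cycle of length $L\ge1768(w+4)$. Then it is induced by a pseudo-Anosov map of a marked sphere with entropy at most $61\,((w+4)/L)^{1/3}$.*

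**Proof** Take $M=w+2$ in Proposition 3.6. For each $\ell\ge1$, the interval $(0,M)$ contains at least $w+1$ fractions of the form $i+1/\ell$ with $i\in\mathbb Z$. By Lemma 2.2, $f$ has at least $w$ unmarked orbits of least period $\ell$. Mark the required number of each period, and apply (P1). ∎

## 4 Bounds for the least dilatation

In this section, $c$ denotes a universal positive constant that may change from line to line.

### 4.1 Lower bounds

**Proposition 4.1** *If a pseudo-Anosov homeomorphism $f$ with $N$ marked points has a twist of order $M$, then*
$$h(f)\ge\min\{1/40,\ c\,(M/N)^{1/3}\}.$$

**Proof** Suppose that $h=h(f)\le1/40$, and put $t=1/(20h)\ge2$. The interval $(0,M)$ contains at least $cMt^2$ reduced fractions with denominator at most $t$. Lemmas 2.2 and 2.1(2) give $cMt^2\le20Nh$, and hence $h^3\ge cM/N$. ∎

**Proposition 4.2** *Let $f$ be pseudo-Anosov on $(S^2,X)$, with $N=|X|$. Let $Y\subset X$ be invariant, and suppose that $f^k$ fixes $Y$ pointwise, where $k\ge1$.*

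1. *If $|Y|\ge3$, then $h(f)\ge c\log N/(kN)$.*
2. *If the class of $f$ on $(S^2,Y)$ has infinite order, then $h(f)\ge c/(kN^{1/3})$.*

**Proof** (1) A cyclic cover of degree $5$, branched over three points of $Y$, has genus $2$. The map $f^k$ lifts to a pseudo-Anosov map of this cover with $N'=5N-12$ marked points. Tsai's theorem [Ts] states that such a map has entropy at least $c(\log N')/N'$.

(2) Let $\phi$ be the class of $f^k$ on $(S^2,Y)$. Disjoint, non-isotopic essential curves give different partitions of $Y$. Hence $\phi$ preserves each curve of its canonical reduction system, and each side of that curve. Every complementary piece is thus a sphere with at least three punctures, all of them fixed. On each piece, $\phi$ is either the identity or pseudo-Anosov.

If some piece is pseudo-Anosov, Lemma 2.1(1) shows that its entropy exceeds $1/10$. Then $k\,h(f)>1/10$ by (P2).

Otherwise $\phi$ is a nontrivial product of twists. Choose a reduction curve $\gamma$ with nonzero exponent. Each of the two pieces adjacent to $\gamma$ has at least two other punctures. For each piece, choose two points of $Y$ lying at or beyond two such punctures. Relative to these four points, $\gamma$ is the only essential reduction curve. So $f^k$ has a twist of some order $M\ge1$, and Proposition 4.1 applies to $f^k$. ∎

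**Proof of Theorem 1.3** Apply Proposition 4.2(2), taking $Y$ to be $\infty$ together with the points of the sub-braid. ∎

### 4.2 Prescribed permutations

A mapping class of finite order on a marked sphere is represented by a conjugate of a rotation. It therefore either fixes every marked point, or fixes at most two and permutes the rest in cycles of equal length. We call this the *rotation condition*.

**Proof of Theorem 1.2** Let $Y$ consist of $\infty$ and the points in the cycles of $\mu$.

(1) The lower bound is Lemma 2.1(1). For the upper bound, we use the braids $\sigma_{a,b}$ of Hironaka and Kin, with $a\ge2$ and $b-a\in\{2,3\}$. These permute their $a+b+1$ strands cyclically. By [HK, Theorems 3.11 and 3.20], they are pseudo-Anosov and their dilatations satisfy
$$\lambda^{a+b+1}+1=2(\lambda^{a+1}+\dots+\lambda^b).$$
Hence $\lambda^{a+1}<6$, which settles the case of empty $\mu$. There is exactly one unmarked singularity [HK, Lemma 3.16], and it is necessarily fixed. Marking it settles the case $\mu=(1)$.

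(2) Here $|Y|\ge3$, so the lower bound is Proposition 4.2(1). The upper bound is Proposition 3.5, with a pole serving as $\infty$.

(3) For these $\mu$, the permutation of $Y$ violates the rotation condition. The lower bound follows from Proposition 4.2(2). The upper bound is Corollary 3.7, applied to $\pi_n$ together with the fixed point $\infty$. ∎

**Proof of Theorem 1.1** Choose $\pi$ uniformly at random. For large $n$, each of the following three events has probability at least $1-\epsilon/3$.

First, $\pi$ has a cycle of length at least $\epsilon n/3$. Indeed, the length of the cycle through a given letter is uniformly distributed on $\{1,\dots,n\}$.

Second, no cycle length occurs more than $w$ times, for a suitable $w=w(\epsilon)$. This follows from Markov's inequality, since the expected number of pairs of cycles of equal length is at most $\sum_\ell1/(2\ell^2)<1$.

Third, $\pi$ has two cycles of different lengths in $[2,B]$, for a suitable $B=B(\epsilon)$. Indeed, the numbers of cycles of lengths $\ell=2,\dots,B$ converge jointly to independent Poisson variables with means $1/\ell$ (see [AT]), and $\sum1/\ell$ diverges.

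On the first two events, Corollary 3.7 applies to $\pi$ together with $\infty$, and gives the upper bound. On the third, the union $Y$ of the two short cycles violates the rotation condition. Proposition 4.2(2), with $k\le B^2$, gives the lower bound. ∎

## 5 Further discussion and questions

The proof of Theorem 1.1 does not use the fixed point $\infty$, so it applies equally to a sphere with $n$ marked points. Pseudo-Anosov classes on the sphere with $2g+2$ marked points correspond to hyperelliptic pseudo-Anosov classes in genus $g$, with the same dilatations (see [BH] and [HK, Proposition 2.10]). We obtain the following.

**Corollary 5.1** *For each $\epsilon>0$ there is a constant $C$ with the following property for large $g$. For all but a proportion $\epsilon$ of the permutations of the Weierstrass points, the least entropy of a hyperelliptic pseudo-Anosov class inducing that permutation lies between $C^{-1}g^{-1/3}$ and $Cg^{-1/3}$.*

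Without a prescribed permutation, the order is $1/g$ [HK].

Propositions 3.6 and 4.1 also agree in their dependence on $M$. For $N\ge1768(M+2)$, the least entropy of a pseudo-Anosov map with $N$ marked points and a twist of order $M$ is comparable to $(M/N)^{1/3}$, with universal constants.

The constants in Theorem 1.2 depend on $\mu$, and we have not determined this dependence.

**Question 5.2** Is there a formula for $\delta(\pi)$, up to a universal factor, that holds for every cycle type?

Theorem 1.2 can also be read as comparing a pseudo-Anosov map with the class obtained by forgetting its long cycle. This suggests a version in higher genus.

**Question 5.3** Let $\phi$ be a mapping class of infinite order and zero entropy on a closed surface of genus at least $2$. Among pseudo-Anosov maps with $n$ marked points that become $\phi$ when the points are forgotten, does the least entropy have order $n^{-1/3}$?
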